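\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\pv}{\mathrm{p.v.}\!}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Corners of arbitrary angle for the Muskat equation]
{Desingularization of corners of arbitrary angle\\ for the Muskat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Muskat equation for an initial graph with finitely many corners, with no restriction on their angles or tilts, or on the size of the slope. We construct a solution which is smooth for small positive times. Near each corner it is asymptotic to a self-similar profile whose center moves by an explicit multiple of $t\log(1/t)$.

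The profiles are shown to exist for every pair of slopes by global continuation. The main step is to prove that a convex profile has no point of zero curvature.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Muskat equation governs the interface between two fluids of different densities in a porous medium. It is parabolic when the heavier fluid is below. A corner, however, is invariant under its scaling, so parabolicity alone does not decide whether the corner is smoothed out.

Garc\'ia-Ju\'arez, G\'omez-Serrano, Haziot and Pausader \cite{GGHP} proved that finitely many corners of small slope are smoothed instantly, while drifting by an amount of order $t\log(1/t)$. In this paper we prove that this happens for all corners of a Lipschitz graph, including acute and asymmetric ones, and we compute the drift.

\subsection{Presentation of the problem}

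For fluids of equal viscosity, the interface $\eta(t,x)$ solves \cite{CG}
\[
\partial_t\eta=\frac1\pi\int_\R\frac{\partial_x\Delta_\alpha\eta}{1+(\Delta_\alpha\eta)^2}\,d\alpha,
\qquad \Delta_\alpha\eta(x)=\frac{\eta(x)-\eta(x-\alpha)}{\alpha}.
\]
As in \cite{GGHP}, we allow linear growth by working with the slope $h=\partial_x\eta$. Set
\[
Q(p)=\frac1{1+p^2},\qquad D_h(x,y)=\frac1{y-x}\int_x^yh,\qquad F(D,p)=2(D-p)(1+Dp)Q(D)^2 .
\]
The equation for the slope is (see \cite{Cam})
\begin{equation}\label{muskat}
\partial_th+V_h\,\partial_xh=\frac1\pi\,\pv\int_\R\frac{F(D_h(x,y),h(x))}{(y-x)^2}\,dy,
\qquad V_h(x)=\frac1\pi\,\pv\int_\R\frac{Q(D_h(x,y))}{y-x}\,dy .
\end{equation}
The velocity $V_h$ diverges for an asymmetric wedge. The difference $u_h(x)=V_h(x)-V_h(0)$, written as a single integral, does not. We call $k$ a \emph{profile} if $k(x/t)$ solves \eqref{muskat} with $u_h$ in place of $V_h$, that is,
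\begin{equation}\label{profile}
(u_k-x)\,k'=\frac1\pi\,\pv\int_\R\frac{F(D_k(x,y),k(x))}{(y-x)^2}\,dy .
\end{equation}

\subsection{Statement of the main results}

\begin{theorem}\label{thm:profile}
For any real numbers $s^-\neq s^+$ there is a profile $k$ with $k(\pm\infty)=s^\pm$. The functions $k'$ and $xk'$ belong to $H^m(\R)$ for all $m$, the derivative $k'$ never vanishes, and
\begin{equation}\label{tail}
\lim_{x\to\pm\infty}x^2k'(x)=\frac{s^+-s^-}{\pi\,(1+(s^\mp)^2)} .
\end{equation}
If $s^\pm=\pm s$, then $k$ can be taken odd, and $k(x/t)$ is an exact self-similar solution of \eqref{muskat} starting from the wedge $\eta_0=s|x|$.
\end{theorem}

Now let $a_1<\dots<a_M$. Let $h_0\in L^\infty(\R)$ be locally absolutely continuous away from these points, and assume that
\begin{equation}\label{data}
h_0'\in L^2(\R\setminus\{a_1,\dots,a_M\}),\qquad h_0-\ell_\pm\in L^2(\R_\pm)\quad\text{for constants with }|\ell_+|=|\ell_-| .
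\end{equation}
Put $s_j^\pm=h_0(a_j\pm0)$, assume $s_j^+\neq s_j^-$, and let
$h_c=h_0-\sum_j(s_j^+-s_j^-)\mathbf 1_{x>a_j}$ be the continuous part of $h_0$.

\begin{theorem}\label{thm:main}
Let $h_0$ satisfy \eqref{data}, and let $k_j$ be a profile given by Theorem~\ref{thm:profile} for the slopes $s_j^\pm$. There are $T_0>0$ and a smooth solution of \eqref{muskat} on $(0,T_0]\times\R$ of the form
\[
h(t,x)=h_c(x)+\sum_{j=1}^M\Big[k_j\Big(\frac{x-x_j(t)}t\Big)-s_j^-\Big]+g(t,x),
\]
where
\begin{gather}
x_j(t)=a_j+\frac1\pi\Big(\frac1{1+(s_j^+)^2}-\frac1{1+(s_j^-)^2}\Big)\,t\log\frac1t+O(t),\label{law}\\
t^{-1/2}\|g(t)\|_{L^2}+\|g(t)\|_{L^\infty}+t^{1/2}\|\partial_xg(t)\|_{L^2}\lesssim t^{1/5}.\label{gbound}
\end{gather}
Moreover, $\|\partial_x^mh(t)\|_{L^\infty}\lesssim_m t^{-m}$ for all $m\geq0$, and $\|h(t)-h_0\|_{L^2}\to0$ as $t\to0$.
\end{theorem}

\begin{remark}
The law \eqref{law} does not depend on the decomposition. Since $k_j$ is strictly monotone, the points near $a_j$ where $h(t)$ takes a given value strictly between $s_j^-$ and $s_j^+$ lie within $O(t)$ of $x_j(t)$. The logarithmic term vanishes exactly when the corner is symmetric.
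\end{remark}

\begin{remark}
The condition $|\ell_+|=|\ell_-|$ makes $V_h$ finite, and plays the role of the $L^p$ condition in \cite{GGHP}. A global result cannot be expected at this level of generality, since large graphs may turn over \cite{CCFGL}.
\end{remark}

\begin{remark}
We do not prove uniqueness, either of the profiles or of the solution. For small data, the theorem of \cite{GGHP} also gives uniqueness in its class and global existence, and allows oscillating discontinuities. Those parts of it are not contained in Theorem~\ref{thm:main}.
\end{remark}

\subsection{Historical considerations}

Local well-posedness for large data holds in the critical spaces $H^{3/2}$, by Alazard and Nguyen \cite{AN}, and $\dot C^1\cap L^2$, by Chen, Nguyen and Xu \cite{CNX}. The latter work also allows small jumps of the slope. Larger jumps have been reached through maximum principles \cite{CCGS,DLL}. Cameron \cite{Cam} obtained global classical solutions when $(\sup h_0)(\sup(-h_0))<1$. Xu, Cameron, Chen, Hu and Nguyen \cite{XCCHN} localized this condition. Their theorem covers corners with $s^-s^+>-1$, that is, obtuse corners, and is the widest range of angles known to us. It does not describe the shape or the motion of the corners. The restriction comes from the factor $1+Dp$ in $F$, which changes sign at an acute corner. In the one-phase problem acute corners do in fact persist \cite{APW,AK}.

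Self-similar solutions were constructed for $s^\pm=\pm s$ with $|s|\ll1$ by Garc\'ia-Ju\'arez, G\'omez-Serrano, Nguyen and Pausader \cite{GGNP}; see Na \cite{Na} for three dimensions. The computations in \cite{GGNP} suggest that such solutions exist for every $s$. Theorem~\ref{thm:profile} proves this.

Several of our tools come from elsewhere. The logarithmic shift of the corners is the idea of \cite{GGHP}. Degree theory was used by Jia and \v Sver\'ak \cite{JS} to find large forward self-similar solutions of the Navier--Stokes equations, and recently in \cite{CCGGP} for small capillary corners. Preserving a sign along a branch goes back to Rabinowitz \cite{Rab}. Solving from $\log t=-\infty$ around a possibly unstable profile is in the spirit of \cite{JS2}.

\subsection{Outline of the paper}

In Section~\ref{sec:prelim} we write \eqref{profile} as a singular integral equation for $k'$ and show that it is Fredholm. Section~\ref{sec:convex} is the core of the paper: a nondecreasing profile has $k'>0$. At a point where $|k|\leq\sqrt3$ this follows from the equation at that point. At a steeper point we also use the equation along the rest of the curve. In Section~\ref{sec:profiles} we prove that nondecreasing profiles form a compact set, and deduce Theorem~\ref{thm:profile}.

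In Section~\ref{sec:approx} we glue the profiles into an approximate solution. We do not know that they are stable, but we show in Section~\ref{sec:linear} that their unstable spectrum is discrete. This suffices to correct the approximate solution, which is done in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|_p$ for the $L^p$ norm, $Hv(x)=\frac1\pi\pv\int\frac{v(y)}{x-y}dy$, and $\Lambda=H\partial_x$. We use the spaces
\[
\cE^m=\{h\in L^\infty:\ h'\in H^{m-1}\},\qquad X^m=\{v:\ v,\,xv\in H^m\},
\]
and the space $C(\overline\R)$ of continuous functions with limits at $\pm\infty$. For $m\geq1$, $\cE^m$ is an algebra which acts by multiplication on $H^l$ for $0\le l\leq m$, and $X^m$ embeds compactly in $L^1\cap H^{m-1}$.

\subsection{Reformulation of the problem}

For $h\in L^\infty$, let $z(x)=x+i\int_0^xh$ and
\[
\cC_hv(x)=\frac1\pi\,\pv\int\frac{v(y)\,dy}{z(y)-z(x)},\qquad
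K_hv=\Re\big[z'^2\,\cC_h(v/z'^2)\big].
\]
We use two classical theorems.

\smallskip
(A) The operator $\cC_h$ is bounded on $L^2$, and hence from $L^\infty$ to $BMO$, with norms controlled by $\|h\|_\infty$ \cite{CMM}. The change of variable $x\mapsto\Re z(x)$ extends this to complex $h$ with $|\Im h|\leq\frac12$. Consequently $\cC_h$ depends analytically on $h\in L^\infty$ in these operator norms.

(B) We have $\|[b,H]\|_{L^2\to L^2}\lesssim\|b\|_{BMO}$ \cite{CRW}. In particular $|\langle bv,Hv\rangle|\lesssim\|b\|_{BMO}\|v\|_2^2$.
\smallskip

Let $h\in\cE^1$ be real. Let $U_h$ be the representative of $\cC_h1$ which vanishes at $0$, so that $u_h=\Re U_h$. Integration by parts gives
\begin{equation}\label{ident}
(\cC_hv)'=z'\,\cC_h\big((v/z')'\big),\qquad U_h'=-iz'\,\cC_h(h'/z'^2),
\end{equation}
and therefore
\begin{equation}\label{normal}
-\big(\Im(z'U_h)\big)'=K_hh'-u_hh' .
\end{equation}
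Differentiating the left side under the integral sign instead, we find that the right side of \eqref{muskat} equals $K_hh'$. Thus \eqref{muskat} and \eqref{profile} become
\[
\partial_th=\mathcal M(h):=(K_h-V_h)h'\qquad\text{and}\qquad P_kk'=0,\quad\text{where}\quad P_hv:=(x-u_h)v+K_hv .
\]

\subsection{Function space lemmas}

\begin{lemma}\label{lem:maps}
Let $m\geq1$.

(i) The maps $h\mapsto K_h\in\mathcal L(H^m)$, $h\mapsto u_h'\in H^{m-1}$ and $h\mapsto P_h\in\mathcal L(X^m,H^m)$ are smooth on $\cE^m$, with all derivatives bounded on bounded sets. Moreover,
\begin{equation}\label{comm}
\|[\partial^m,P_h]v\|_2\leq C(\|h\|_{\cE^m})\,\|v\|_{H^{m-1}}^{1/2}\|v\|_{H^m}^{1/2}.
\end{equation}

(ii) Let $\ell=\ell_\pm$ on $\R_\pm$ with $|\ell_+|=|\ell_-|$, and let $h\in\cE^1$ satisfy $h-\ell\in L^2$. Then
\begin{equation}\label{drift}
V_h(x)=\frac1\pi\int_0^\infty\big[Q(D_h(x,x+\alpha))-Q(D_h(x,x-\alpha))\big]\frac{d\alpha}\alpha
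\end{equation}
converges absolutely, and the range $\alpha>1$ contributes $O(|\ell_+|+\|h-\ell\|_2)$. The map $g\mapsto V_{h+g}-V_h$ is smooth from the unit ball of $H^1$ to $\cE^1$, with bounds depending only on $\|h\|_{\cE^1}$.
\end{lemma}

\begin{proof}
Smoothness in (i) follows by induction from (A) and \eqref{ident}, together with $|u_h(x)|\leq\|u_h'\|_2|x|^{1/2}$. In each term of the commutator, $v$ carries at most $m-1$ derivatives. If a coefficient carries $m$ derivatives, we put it in $L^2$ and estimate the other factor by $\|\cdot\|_\infty^2\lesssim\|\cdot\|_2\|\cdot\|_{H^1}$. All other coefficients are bounded.

For (ii), note that
\[
|D_g(x,x\pm\alpha)|\leq\alpha^{-1/2}\|g\|_2,\qquad |D_g(x,x\pm\alpha)-g(x)|\leq\alpha^{1/2}\|g'\|_2 .
\]
For $h=\ell$, the bracket in \eqref{drift} vanishes when $\alpha<|x|$ and is $O(|\ell_+x|/\alpha)$ otherwise. These bounds give the statements in $L^\infty$, and $V_h'=u_h'$ is covered by (i).
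\end{proof}

\begin{lemma}\label{lem:coercive}
For each $h_*\in C(\overline\R)$ there is $\delta>0$ such that, if $h\in\cE^1$ and $\|h-h_*\|_\infty\leq\delta$, then for $v\in X^m$
\begin{align}
\|\partial^mv\|_2^2&\leq C(h_*,m)\big(|\langle P_h\partial^mv,H\partial^mv\rangle|+\|v\|_1^2\big),&&m\geq0,\label{coer0}\\
\|v\|_{X^m}&\leq C(h_*,m,\|h\|_{\cE^m})\big(\|P_hv\|_{H^m}+\|v\|_1\big),&&m\geq1,\ h\in\cE^m.\label{coer}
\end{align}
If $m\geq1$ and $h\in\cE^m\cap C(\overline\R)$, then $P_h:X^m\to H^m$ is Fredholm of index one.
\end{lemma}

\begin{proof}
Choose $\tilde h$ with $\tilde h'\in C_c^\infty$ and $\|\tilde h-h_*\|_\infty\leq\delta$, and put $g=\partial^mv$. By (A) and (B),
\[
|\langle(P_h-P_{\tilde h})g,Hg\rangle|\leq C(\|h_*\|_\infty)\,\delta\,\|g\|_2^2 .
\]
The kernel of $K_{\tilde h}+Q(\tilde h)H$ is smooth, and it and its derivatives are $O(\langle x-y\rangle^{-1})$. Hence $\|K_{\tilde h}g+Q(\tilde h)Hg\|_2\lesssim\|v\|_1$. With $a=x-u_{\tilde h}$, integration by parts gives
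\[
|\langle ag,Hg\rangle|=\frac1{2\pi}\Big|\iint\frac{a(x)-a(y)}{x-y}\,g(x)g(y)\,dx\,dy\Big|\lesssim\|v\|_1^2 .
\]
Since $Q(\tilde h)$ is bounded below in terms of $\|h_*\|_\infty$, \eqref{coer0} follows for small $\delta$. Then \eqref{comm} and interpolation bound $\|v\|_{H^m}$ by the right side of \eqref{coer}. To bound $xv=P_hv+u_hv-K_hv$, we use $\|u_hv\|_{H^m}\leq\frac12\|xv\|_{H^m}+C\|v\|_{H^m}$.

By \eqref{coer}, the operators $P_{\lambda h}$, $0\leq\lambda\leq1$, form a continuous path of semi-Fredholm operators, so they have the same index. For a constant slope $s$ we have $P_s=x-Q(s)H$, which on the Fourier side is $i(\partial_\xi+Q(s)\operatorname{sgn}\xi)$. Integrating from $\xi=0$ shows that this operator is onto, and that its kernel is spanned by
\begin{equation}\label{poisson}
w_s(x)=\frac1\pi\,\frac{Q(s)}{Q(s)^2+x^2}.
\end{equation}
The index is therefore one.
\end{proof}

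\section{Strict convexity of the profiles}\label{sec:convex}

\begin{proposition}\label{prop:strict}
Let $k$ be bounded, nondecreasing and nonconstant, with $k'\in H^m$ for all $m$. If
\begin{equation}\label{beta}
(x+\beta-u_k)k'+K_kk'=0
\end{equation}
for some $\beta\in\R$, then $k'>0$ everywhere.
\end{proposition}

We argue by contradiction. Up to a change of $\beta$, the hypotheses are invariant under translations and under $k(x)\mapsto-k(-x)$. So we may assume that $k'(0)=0$ and $s:=k(0)\geq0$. Then $k'(y)=O(y^2)$, and \eqref{beta} gives
\begin{equation}\label{flat}
(K_kk')(0)=(K_kk')'(0)=0 .
\end{equation}

The following notation is local to this section. Let $f(y)=\int_0^yk$ and
\begin{gather*}
\zeta=y+if(y),\qquad r=|\zeta|,\qquad \theta=\arctan k(y),\qquad D=\tan\phi=f(y)/y,\\
\theta_0=\arctan s,\qquad \tau=e^{i\theta_0}=c+i\sigma,\qquad\psi=\phi-\theta_0,\\
E=f-sy\geq0,\qquad T=yk-f\geq0,\qquad\delta=|D-s|=E/|y|,\qquad S=\delta^2Q(D).
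\end{gather*}
We call the parts $y<0$ and $y>0$ of the graph of $f$ its left and right branches.

\subsection{The equation at the flat point}

On the part of $[-\infty,0)$ where $T>0$, define a positive measure by $\nu([-\infty,y])=1/T(y)$. Thus $d\nu=|y|\,dk/T^2$, plus a possible atom at $-\infty$. Since $|d\delta/dy|=T/y^2$, Fubini's theorem gives
\begin{equation}\label{fubini}
\int_{-\infty}^0\Phi'(\delta)\,\frac{dy}{y^2}=\int\Phi(\delta)\,d\nu\qquad\text{if }\Phi(0)=0\text{ and }\Phi'(\delta)=O(\delta).
\end{equation}
For $\Re Z>0$, we use $dy=\frac12(1+e^{-2i\theta})d\zeta$ and integrate by parts to get
\begin{equation}\label{W}
W(Z):=\int_{y<0}\frac{e^{-2i\theta}d\theta}{Z-\zeta}
=-i\int_{-\infty}^0\Big[\frac1{(\zeta-Z)^2}-\frac1{(y+isy-Z)^2}\Big]dy .
\end{equation}
Let $B(\rho)=\Re\big(\tau^2W(\rho\tau)\big)$, which is $C^1$ on $[0,\infty)$. On the right branch put
\[
dA=\frac{\sin2\psi}{r^2}\,dy,\qquad A=\int_{y>0}dA,\qquad A_1=2\int_0^\infty\frac{\sin3\psi}{r^3}\,dy .
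\]
Since $k'dy/z'^2=e^{-2i\theta}d\theta$, the conditions \eqref{flat} say that $\Re\int_\R\tau^{n+1}\zeta^{-n}e^{-2i\theta}d\theta=0$ for $n=1,2$. Integrating by parts on the right branch as in \eqref{W}, we rewrite them as
\begin{equation}\label{AB}
A=B(0),\qquad A_1=B'(0).
\end{equation}

\begin{lemma}\label{lem:B}
Let $\xi=c\rho$ and $T_\xi=T+\xi(s-k)$. Then $B(\rho)=c^2\int S\,m_\rho\,d\nu$, where
\begin{equation}\label{mrho}
m_\rho=\Big(1+\frac\xi{|y|}\Big)\frac{T^2}{T_\xi^2}\,\frac{r^2}{|\zeta-\rho\tau|^2}\leq\Big(1+\frac\xi{|y|}\Big)^{-1}\frac{r^2}{|\zeta-\rho\tau|^2}
\end{equation}
for finite $y$, and $m_\rho=T/T_\xi$ at $y=-\infty$. Moreover,
\begin{equation}\label{Bprime}
-B'(0)\geq c^3\int\frac{S\,\Gamma}{|y|}\,d\nu,\qquad\Gamma:=\frac{3+D^2+2sD}{1+D^2}\geq2-\frac1c,
\end{equation}
and the first inequality is strict unless the left branch is straight.
\end{lemma}

\begin{proof}
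On the left branch, $\Im\frac{(1+is)^2}{(1+iD)^2}=2\delta(1+sD)Q(D)^2=\frac{dS}{d\delta}$. Hence \eqref{W} and \eqref{fubini} give $B(0)=c^2\int S\,d\nu$. Now extend the left branch along its tangent up to $\rho\tau$, and apply this formula with $\rho\tau$ as the origin. The function $E$ is unchanged, while $|y|$, $T$ and $r$ become $|y|+\xi$, $T_\xi$ and $|\zeta-\rho\tau|$. Since $S\,d\nu=E^2|y|\,dk/(Tr)^2$, this yields the formula for $B(\rho)$.

We have $T_\xi/T=1+\frac\xi{|y|}(1+E/T)$. This gives the inequality in \eqref{mrho}, and also
\[
-\partial_\rho m_\rho\big|_{\rho=0}=\frac c{|y|}\Big(\frac{2E}T+\Gamma\Big).
\]
For small $\rho$ we have $m_\rho\leq1$ near $y=0$ and at $-\infty$, and $m_\rho\leq1+C\rho$ elsewhere. So Fatou's lemma applies to $(1-m_\rho)/\rho$. Finally, $\Gamma=2+c^{-1}\cos(2\phi-\theta_0)$.
\end{proof}

The proof did not use the sign of $s$. By reflection, the lemma also applies to the right branch, with $A$ and $A_1$ in place of $B(0)$ and $-B'(0)$. At least one branch is not straight, so \eqref{AB} gives $A>0$. If $c\geq\frac12$, then $\Gamma\geq0$, and we get $A_1-B'(0)>0$, contradicting \eqref{AB}.

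From now on $c<\frac12$. Put $\epsilon=\frac\pi2-\theta_0<\frac\pi6$, so that $c=\sin\epsilon$ and $\epsilon\leq\frac\pi3c$. On the right branch $r$ is increasing, $\psi$ is nondecreasing, and
\begin{equation}\label{right}
0\leq\psi<\epsilon,\qquad dy=\cos\phi\,dr-r\sin\phi\,d\psi\leq\cos\phi\,dr\leq c\,dr .
\end{equation}
There we also have $2\sin3\psi\geq\frac4{\sqrt3}\sin2\psi$, so
\begin{equation}\label{A1}
B'(0)=A_1\geq\frac4{\sqrt3}\int\frac{dA}r>0 .
\end{equation}
By \eqref{Bprime}, $D$ is then negative somewhere on the left branch. Hence $f$ has exactly one negative zero. After a dilation, which only multiplies the term $x$ in \eqref{beta} by a positive constant, we may assume that $f(-1)=0$. Define
\[
\varkappa=\nu([-\infty,-1])=-\frac1{k(-1)},\qquad b=\varkappa+\int_{(-1,0)}S\,d\nu .
\]
For $y\leq-1$ we have $D\leq0$, and so $S\geq1$.

\begin{lemma}\label{lem:small}
We have $\displaystyle\int\frac{dA}r\leq\frac{\sqrt3}4(1-2c)A$ and $b\leq0.21\,(1-2c)$.
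\end{lemma}

\begin{proof}
If $\Gamma<0$, then $y<-1$ and $2s|D|>3+D^2$. This gives $\delta=s+|D|>\frac{3(1+D^2)}{2|D|}$, hence $S>\frac94$ and $S\leq\frac95(S-1)$. Since $A-c^2b=c^2\int_{[-\infty,-1]}(S-1)\,d\nu$, we deduce from \eqref{Bprime} and \eqref{A1} that
\[
0<\int\frac{dA}r\leq\frac{\sqrt3}4(1-2c)\min\Big\{A,\ \frac95(A-c^2b)\Big\}.
\]
By \eqref{right}, the density of $dA$ in the variable $1/r$ is at most $2\sin\psi\,\sin(\epsilon-\psi)\leq1-\sigma$. Therefore
\[
\int\frac{dA}r\geq\frac{A^2}{2(1-\sigma)}\geq\frac{4c^2b\,(A-c^2b)}{2(1-\sigma)}=2(1+\sigma)\,b\,(A-c^2b).
\]
Thus $b\leq\frac{9\sqrt3}{40(1+\sigma)}(1-2c)$, and $\sigma>\frac{\sqrt3}2$.
\end{proof}

\subsection{The equation away from the flat point}

We integrate \eqref{beta} twice, using the conservative form of the equation, as in \cite{CCGS}. Let
\[
\Theta(x)=\pv\int_\R\Big[\arctan D_k(x,y)-\arctan D_k(0,y)+\Im\frac{z(x)}{z(y)}\Big]dy .
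\]
Then $\Theta'=-\pi\Im(z'U_k)$ and $\Theta(0)=\Theta'(0)=0$. By \eqref{normal} and \eqref{beta}, $(\Theta+\pi\beta E)''$ is a positive multiple of $-xk'$. Hence
\begin{equation}\label{sign}
\Theta+\pi\beta E\leq0\quad\text{for }x>0,\qquad\Theta+\pi\beta E\geq0\quad\text{for }x<0 .
\end{equation}
We use the second inequality at $x=-1$ to bound $\beta$ from below. We then average the first over the right branch.

\begin{lemma}\label{lem:beta}
We have $\pi\beta/c\geq\pi\sigma-2.97\,b$.
\end{lemma}

\begin{proof}
Write $\Theta(-1)=\pv\int q(y,f(y))\,dy$, where
\[
q(y,Y)=\arctan\frac Y{y+1}-\arctan\frac Yy+\frac Y{y^2+Y^2},\qquad
\partial_Yq=\Re\frac1{Z^2(Z+1)},\quad Z=y+iY .
\]
For $y<-1$ we have $f\geq0$, and so $q=\frac f{y^2+f^2}-\int_y^{y+1}\frac{f\,dt}{t^2+f^2}\leq0$. For $y>0$ and $Y\geq sy$, the argument of $Z^2(Z+1)$ lies in $[\frac{2\pi}3,\frac{3\pi}2]$. Hence $q(y,f)\leq q(y,sy)$ for $y>0$.

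For $y=-t\in(-1,0)$ we have $0\leq D\leq s$, and
\[
-t^2\frac d{dp}\,q(-t,-pt)=2tQ(p)^2+(2t-1)Q(p)\,\frac{t(1-t)}{(1-t)^2+p^2t^2}.
\]
The integral of the last fraction over $D<p<s$ is an angle in $[0,\frac\pi2]$. Its sine is
\[
\frac{t(1-t)\delta}{|1-t+iDt|\,|1-t+ist|},
\]
which is at most $\delta\sqrt{Q(D)}/s$ when $t\geq\frac12$. Therefore, with $D=s-\delta$,
\[
y^2\big[q(y,f)-q(y,sy)\big]\leq\Phi'(\delta):=\int_D^s2Q^2+\frac{\pi\delta}{2s}\,Q(D)^{3/2}.
\]
Set $\Phi(0)=0$, and $\Phi'=0$ for $\delta>s$. For $\delta\leq s$ we have $\Phi(\delta)\leq(1+\frac\pi{4s})S$, because $Q(s-\delta)$ increases with $\delta$. For all $\delta$,
\[
\Phi(\delta)\leq\int_0^\infty\Big(2pQ(p)^2+\frac\pi2Q(p)^{3/2}\Big)dp=1+\frac\pi2 .
\]
So \eqref{fubini} gives $\Theta(-1)\leq\pv\int_{-1}^\infty q(y,sy)\,dy+(1+\frac\pi2)b$.

Finally, $q(y,sy)=\Im\log(y+c\bar\tau)+c\sigma/y$ and $c\bar\tau-1=\sigma e^{i(\epsilon-\pi)}$. Thus
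\[
\pv\int_{-1}^\infty q(y,sy)\,dy=-\sigma^2(\pi-\epsilon)-c\sigma+c\sigma\log\sigma\leq-\pi\sigma^2,
\]
where we used $\sigma\epsilon\leq c$. Since $E(-1)=\sigma/c$ and $(1+\frac\pi2)/\sigma<2.97$, the claim follows from \eqref{sign}.
\end{proof}

For $x>0$, let $\Theta_1(x)$ be defined like $\Theta(x)$, with the left branch replaced by the tangent ray at $0$. For $y<0$ or $y>x$, the integrand of $\Theta$ is $\Im[\log(1-z/\zeta)+z/\zeta]$ with $z=z(x)$. By \eqref{W},
\begin{equation}\label{split}
\Theta(x)=\Theta_1(x)-\Im G(z(x)),\qquad\text{where }G''=iW,\quad G(0)=G'(0)=0 .
\end{equation}
We parametrize the right branch by $r$ and set
\[
J=\int_0^\infty\frac{2\sin\psi}{r^2}\,dr=c\int_0^\infty E\,\frac{2\,dr}{r^3}.
\]
This is finite, and $0<A\leq cJ$ by \eqref{right}.

\begin{lemma}\label{lem:own}
For $r_0>0$ we have $\displaystyle\int_{r_0}^\infty\Theta_1\,\frac{2\,dr}{r^3}\geq\int\log\frac r{r_0}\,dA-3cJ$.
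\end{lemma}

\begin{proof}
Let $r,\phi,\psi$ denote the values at $x$, and $\tilde r,\tilde\phi,\tilde\psi$ those at $y$.

For $y>x$, write $z/\zeta=te^{-i\gamma}$ with $t=r/\tilde r<1$ and $\gamma=\tilde\psi-\psi\in[0,\frac\pi6]$. The integrand equals
\[
\frac{t^2}2\sin2\gamma+\int_0^t\frac{\lambda^2(\sin3\gamma-\lambda\sin2\gamma)}{|1-\lambda e^{i\gamma}|^2}\,d\lambda\geq\frac{t^2}2\big(\sin2\tilde\psi-\sin2\psi\big).
\]
By \eqref{right}, this range contributes at least $\frac{r^2}2\int_{y>x}dA-r\sin\psi\cos\phi$.

We compute the principal value by removing the set $\tilde r<r_1$. The tangent ray contributes
\[
c\,\Im\int_{r_1}^\infty\Big[\log\Big(1+\frac{re^{i\psi}}\rho\Big)-\frac{re^{i\psi}}\rho\Big]d\rho
=cr\Big[\sin\psi-\psi\cos\psi-\sin\psi\log\frac r{r_1}\Big]+o(1).
\]
For $0<y<x$, convexity shows that the integrand is at least $(r/\tilde r)\sin(\psi-\tilde\psi)$. By the formula for $dy$ in \eqref{right}, these two ranges together contribute at least
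\[
r\int_0^r\big[\sin(\psi-\tilde\psi)\cos\tilde\phi-c\sin\psi\big]\frac{d\tilde r}{\tilde r}-r(1-\cos\psi).
\]
Since $\sin(\psi-\tilde\psi)\geq\sin\psi-\sin\tilde\psi$ and $c-\cos\tilde\phi\leq\sin\tilde\psi$, the bracket is at least $-2c\sin\tilde\psi$. Also $\cos\phi+\tan\frac\psi2\leq c$, because $\cos\phi\leq c-\sigma\sin\psi$. Altogether,
\[
\Theta_1\geq\frac{r^2}2\int_{y>x}dA-cr\sin\psi-2cr\int_0^r\sin\tilde\psi\,\frac{d\tilde r}{\tilde r}.
\]
Integrating against $2\,dr/r^3$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:left}
As $r_0\to0$,
\[
\int_{r_0}^\infty\Im G(z)\,\frac{2\,dr}{r^3}\leq A\Big(\log\frac1{cr_0}+\frac32+\frac{1.1}c\Big)+2.38\,bJ+o(1).
\]
\end{lemma}

\begin{proof}
Split the first integral in \eqref{W} into the ranges $-1<y<0$ and $y<-1$. Accordingly write $G=G_1+G_2$ and $B=B_1+B_2$. Then $G_1$ and $B_1$ are the functions associated with the graph obtained by continuing $f$ along its tangent at $-1$. For $y<-1$, write
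\[
\zeta=iRe^{i\chi},\qquad\theta=-\tfrac\pi2+\vartheta,\qquad\text{so that}\qquad\tfrac1R\leq\chi\leq\tfrac\pi2,\quad R\geq1,\quad0<\vartheta\leq\varkappa .
\]
All integrals in $d\theta$ below are over $y<-1$, and $\int d\theta\leq\varkappa$. Lemma~\ref{lem:small} gives
\begin{equation}\label{angle}
\epsilon+2\varkappa\leq\tfrac\pi3c+0.42(1-2c)\leq\tfrac\pi6 .
\end{equation}

\textbf{Step 1.} We move from the right branch to the tangent ray. We have $\partial_\phi\Im G(Z)=\Re(ZG'(Z))$ for $Z=re^{i\phi}$. We bound this quantity for any $\phi=\theta_0+\psi$ with $0\leq\psi<\epsilon$.

Let $G_0$ be the function $G$ associated with the wedge formed by the tangents at $0$ and $-1$. If $-L\tau$ is its vertex and $\theta_1=\theta(-1)<0$, then
\[
ZG_0'(Z)=r\sin(\theta_0-\theta_1)\,e^{i(\frac\pi2+\psi-\theta_1)}\log(1+re^{i\psi}/L).
\]
The argument of the logarithmic factor, as a complex number, lies in $[0,\psi]$. Hence $\Re(ZG_0')\leq0$.

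Let $\Omega$ be the region between the wedge and the graph over $(-1,0)$. It lies in the third quadrant, so $|\zeta-Z|\geq|\zeta|$ for $\zeta\in\Omega$. By \eqref{W},
\[
|G_1'-G_0'|=\Big|\iint_\Omega\Big[\frac1{(\zeta-Z)^2}-\frac1{\zeta^2}\Big]\Big|\leq2\iint_\Omega|\zeta|^{-2}.
\]
For $0<\lambda<s$, the line through $0$ of slope $s-\lambda$ meets the wedge where $1/|y|=p_0:=1+\varkappa(s-\lambda)$. It meets the graph where $1/|y|=p:=p_0+\int_{(-1,0)}(\delta-\lambda)_+\,d\nu$. In polar coordinates, using $\log(p/p_0)\leq p-p_0$, we get
\[
2\iint_\Omega|\zeta|^{-2}=2\int_0^s\log\frac p{p_0}\,Q(s-\lambda)\,d\lambda\leq\int_{(-1,0)}S\,d\nu .
\]

Next, $G_2'=i\int e^{-2i\theta}\log(1-Z/\zeta)\,d\theta$. By \eqref{angle}, $\epsilon-\psi+2\vartheta\in[0,\frac\pi6]$, and so
\[
\frac1r\Re(ZG_2')=\int\Re\Big[e^{-i(\epsilon-\psi+2\vartheta)}\log\Big(1-\frac Z\zeta\Big)\Big]d\theta\leq\int\Big[\log2+\log_+\frac rR+\frac\pi2\Big]d\theta .
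\]
We conclude that, on the right branch,
\[
\Im G(z)\leq\Im G(r\tau)+r\psi\Big[2.27\,b+\int\log_+\frac rR\,d\theta\Big].
\]
Since $\psi\leq\frac\pi3\sin\psi$ and $\psi\leq\epsilon$, the last term contributes at most $2.38\,bJ+2\epsilon\int d\theta/R$ to the integral in the lemma.

\textbf{Step 2.} On the tangent ray $\partial_r^2\Im G(r\tau)=B(r)$, so
\[
\int_{r_0}^\infty\Im G(r\tau)\,\frac{2\,dr}{r^3}=\frac32B(0)+\int_{r_0}^\infty B(\rho)\,\frac{d\rho}\rho+o(1).
\]
Lemma~\ref{lem:B}, applied to the continued graph, gives $B_1(\rho)\leq B_1(0)/(1+c\rho)$ and $B_1(0)\geq c^2\varkappa$. Put $\gamma=\chi+2\epsilon+2\vartheta$. Direct integration gives
\[
B_2(0)=\int\sin\gamma\,\frac{d\theta}R,\qquad
\int_{r_0}^\infty B_2\,\frac{d\rho}\rho=\int\Big[\sin\gamma\log\frac R{r_0}+(\pi-\chi-\epsilon)\cos\gamma\Big]\frac{d\theta}R+o(1).
\]
Recall that $B(0)=A$. With $v=cR$, the integral in the lemma is thus at most
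\[
A\Big(\log\frac1{cr_0}+\frac32\Big)+2.38\,bJ+\int N\,\frac{d\theta}R+o(1),\qquad
N:=\sin\gamma\log v+(\pi-\chi-\epsilon)\cos\gamma+2\epsilon .
\]

\textbf{Step 3.} It remains to show that
\begin{equation}\label{N}
N\leq1.1\,\big(c^{-1}\sin\gamma+v\big),
\end{equation}
for then $\int N\,d\theta/R\leq\frac{1.1}c(B_2(0)+c^2\varkappa)\leq\frac{1.1}cA$. By \eqref{angle}, $2\epsilon\leq\gamma\leq\frac{5\pi}6$.

If $\gamma\geq\frac\pi2$, then $c^{-1}\sin\gamma\geq1$. Also $\sin\gamma\log v\leq v-c$ and $2\epsilon\leq1+c$. So $N\leq v+1$, and \eqref{N} holds.

If $\gamma<\frac\pi2$, then $c^{-1}\tan\gamma+v\geq2+v^{-1}+v\geq4$. Hence $\pi\cos\gamma\leq\frac\pi4(c^{-1}\sin\gamma+v\cos\gamma)$. We also have
\[
\big(1.1-\tfrac\pi4\big)c^{-1}\geq0.6,\qquad1.1-\tfrac\pi4\cos\gamma\geq\tfrac34\sin\gamma,\qquad\tfrac34v-\log v\geq0.7 .
\]
The right side of \eqref{N} therefore exceeds $N$ by at least $1.3\sin\gamma-2\epsilon\geq1.3\sin2\epsilon-2\epsilon\geq0$.
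\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strict}]
Integrate the first inequality in \eqref{sign} against $2\,dr/r^3$ over $r>r_0$. Insert \eqref{split} and Lemmas~\ref{lem:own} and~\ref{lem:left}. The terms $A\log r_0$ cancel, and letting $r_0\to0$ we obtain
\[
\Big(\frac{\pi\beta}c-3c-2.38\,b\Big)J\leq A\Big(\frac32+\frac{1.1}c\Big)+\int\log\frac1{cr}\,dA .
\]
By Jensen's inequality and Lemma~\ref{lem:small}, the last integral is at most $A\log Y$, where $Y=\frac{\sqrt3(1-2c)}{4c}$. Moreover $\frac32+\log Y\leq\sqrt e\,Y\leq0.72(1-2c)/c$. Using $A\leq cJ$ and Lemmas~\ref{lem:beta} and~\ref{lem:small}, we arrive at
\[
\pi\sqrt{1-c^2}\leq3c+5.35\,b+0.72(1-2c)+1.1\leq2.95-0.7c .
\]
But the left side is concave in $c$, and is larger than $2.95-0.7c$ at both $c=0$ and $c=\frac12$. This is a contradiction.
\end{proof}

\section{Construction of the profiles}\label{sec:profiles}

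By the symmetry $k\mapsto-k$, we may assume that $s^-<s^+$. For $(\lambda,w)\in[0,1]\times X^1$, set
\[
k(x)=s^-+\lambda(s^+-s^-)\int_{-\infty}^xw,\qquad\mathcal F(\lambda,w)=\Big(P_kw,\ \int_\R w-1\Big)\in H^1\times\R .
\]
This map is smooth by Lemma~\ref{lem:maps}. Since $w\mapsto k$ is compact from $X^1$ to $\cE^1$, the derivative $D_w\mathcal F$ is a compact perturbation of $v\mapsto(P_kv,\int v)$. It is thus Fredholm of index zero. For $\lambda=0$, the only zero of $\mathcal F$ is $w_{s^-}$ from \eqref{poisson}, and $D_w\mathcal F$ is invertible there.

\begin{lemma}\label{lem:zeros}
If $\mathcal F(\lambda,w)=0$, then $w\in X^m$ for all $m$, and $x^2w(x)\to\frac1\pi Q(k(\mp\infty))$ as $x\to\pm\infty$. The map $(\lambda,w)\mapsto(1+x^2)w\in L^\infty$ is continuous on $\mathcal F^{-1}(0)$.
\end{lemma}

\begin{proof}
If $w\in X^m$, then $k\in\cE^{m+1}$, so $P_k$ has index one on both $X^{m+1}$ and $X^m$. As $H^{m+1}$ is dense in $H^m$, the cokernel of the first operator is at least as large as that of the second. The same is then true of the kernels, which must therefore coincide. Thus $w\in X^{m+1}$.

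Next, with $v=w/z'^2$, we have
\[
z\,\cC_kv=\cC_k(zv)-\frac1\pi\int v,\qquad\int v=\frac1{(1+ik(-\infty))(1+ik(+\infty))}.
\]
The function $\cC_k(zv)$ lies in $H^1$ and depends continuously on $(\lambda,w)$. Hence $xK_kw\in C(\overline\R)$ depends continuously on $(\lambda,w)$, and its limits at $\pm\infty$ are $-\frac1\pi Q(k(\mp\infty))$. It remains to note that $x^2w=-\frac x{x-u_k}\,xK_kw$ for large $|x|$, and that $|u_k|\lesssim|x|^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:compact}
The set $\mathcal S=\{(\lambda,w)\in\mathcal F^{-1}(0):\ w\geq0\}$ is compact.
\end{lemma}

\begin{proof}
Let $(\lambda_n,w_n)\in\mathcal S$. Choose $c_n$ such that $x-u_{k_n}$ has mean zero on $[c_n-1,c_n+1]$, and translate $c_n$ to the origin. The equation becomes
\begin{equation}\label{shifted}
(x-\Re\tilde U_n)w_n+K_{k_n}w_n=0,
\end{equation}
where $\tilde U_n$ is the representative of $\cC_{k_n}1$ with mean zero on $[-1,1]$. By (A), $\tilde U_n$ is bounded in $BMO$. After passing to a subsequence, $\lambda_n$ converges and the monotone functions $k_n$ converge pointwise to some $k$.

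\textbf{Step 1.} No variation escapes to infinity. By \eqref{normal} and \eqref{shifted}, $N_n=-\Im(z_n'\tilde U_n)$ satisfies $N_n'=-xk_n'$. Since $N_n$ is bounded in $L^1(-1,1)$, it is locally uniformly bounded. For $R\geq1$, its means over $\pm[R,2R]$ are $O(\log2R)$. As $N_n$ is monotone on each half-line, it follows that $\int_{-R}^R|x|k_n'\lesssim\log2R$. Summing dyadically gives $\int_{|x|>R}k_n'\lesssim R^{-1}\log2R$.

\textbf{Step 2.} The limit is continuous. Suppose that $k$ jumps at $a$ from $l_-$ to $l_+>l_-$. For $\rho<1$, let $\mu_n(\rho)$ be the mean of $\tilde U_n$ on $(a-\rho,a+\rho)$. Using the $L^2$ bound for $|y-a|<2\rho$, and the regularity of the kernel elsewhere, we have
\[
\mu_n(\rho)=\frac1\pi\int_{\rho<|y-a|<1}\frac{dy}{z_n(y)-z_n(a)}+O(1),
\]
uniformly in $n$ and $\rho$. Averaging $N_n$ over each half of the interval gives
\[
\Im\big[(1+iD_{k_n}(a,a\pm\rho))\,\mu_n(\rho)\big]=O(1).
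\]
In the limit $n\to\infty$, the two slopes here differ by at least $l_+-l_-$. So the limit of the integral above is bounded uniformly in $\rho$. But that limit is $\big(\frac1{1+il_+}-\frac1{1+il_-}+o(1)\big)\log\frac1\rho$ as $\rho\to0$, a contradiction.

\textbf{Step 3.} By the first two steps, $k\in C(\overline\R)$ and $k_n\to k$ uniformly. By \eqref{shifted}, $P_{k_n}w_n$ is a constant multiple of $w_n$, hence orthogonal to $Hw_n$. So \eqref{coer0} with $m=0$ bounds $\|w_n\|_2$, and then $\tilde U_n'$ is bounded in $L^2$. Since $x-\Re\tilde U_n$ vanishes at $-c_n$, the sequence $c_n$ is bounded. We may assume that it converges, and undo the translations.

Now \eqref{coer} bounds $w_n$ in $X^1$. A subsequence converges in $L^1\cap L^2$, so $k_n$ converges in $\cE^1$ and $P_{k_n}$ converges in $\mathcal L(X^1,H^1)$. Applying \eqref{coer} to $w_n-w_l$ shows that this subsequence is Cauchy in $X^1$.
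\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
By Proposition~\ref{prop:strict}, \eqref{poisson} and Lemma~\ref{lem:zeros}, each $(\lambda,w)\in\mathcal S$ satisfies $\inf(1+x^2)w>0$. Hence $\mathcal S$ is relatively open in $\mathcal F^{-1}(0)$. Fredholm maps are locally proper, so the compact set $\mathcal S$ has a closed neighborhood $\mathcal O$ on which $\mathcal F$ is proper and has no other zeros.

By the Sard--Smale theorem \cite{Smale}, the regular values of a smooth Fredholm map between separable Banach spaces are dense. The preimage in $\mathcal O$ of a small regular value is a compact one-dimensional manifold whose boundary lies in $\lambda\in\{0,1\}$. It has exactly one point with $\lambda=0$, so it has a point with $\lambda=1$. Letting the regular value tend to zero, we find $(1,w)\in\mathcal S$. The corresponding $k$ is the desired profile, and \eqref{tail} follows from Lemma~\ref{lem:zeros}.

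If $s^\pm=\pm s$, we repeat the argument with $w$ even and $k=2\lambda s\int_0^xw$. Then $P_k$ maps even functions to odd functions, and has index one between these subspaces by the proof of Lemma~\ref{lem:coercive}. For odd $k$ we have $V_k(0)=0$, so $V_k=u_k$.
\end{proof}

\section{The approximate solution}\label{sec:approx}

From now on, constants may depend on $h_0$ and on the profiles $k_j$. Fix $d\in(0,1)$ less than a tenth of the distance between any two corners. Let $\varphi_t$ be a standard mollifier at scale $t$. For small $t$ and $|x_j-a_j|\leq d$, put
\[
k_j^t(x)=k_j\Big(\frac{x-x_j}t\Big),\qquad w_j=\partial_xk_j^t,\qquad\bar h=\varphi_t*h_c+\sum_j(k_j^t-s_j^-).
\]
By \eqref{tail}, $|w_j|\lesssim t/(t^2+|x-x_j|^2)$.

\subsection{Determining the motion of the corners}

We have $\|\bar h-\ell\|_2\lesssim1$ and $\|\bar h'\|_\infty\lesssim1/t$. So \eqref{drift} gives $|V_{\bar h}|\lesssim\log(1/t)$, which is integrable in time. By Carath\'eodory's existence theorem, the system
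\begin{equation}\label{ode}
\dot x_j=V_{\bar h}(x_j),\qquad x_j(0)=a_j,
\end{equation}
has a solution for small $t$, and we fix one. For $|x-x_j|\leq d$ we then have
\begin{equation}\label{close}
|\bar h-k_j^t|\lesssim\big(|x-x_j|+t\log\tfrac1t\big)^{1/2}.
\end{equation}
Consequently, for $t\leq\alpha\leq d$,
\[
D_{\bar h}(x_j,x_j\pm\alpha)=s_j^\pm+O\Big(\frac t\alpha\log\frac{2\alpha}t+\big(\alpha+t\log\tfrac1t\big)^{1/2}\Big).
\]
The other values of $\alpha$ contribute $O(1)$ to \eqref{drift}. Hence $\dot x_j=\frac1\pi(Q(s_j^+)-Q(s_j^-))\log\frac1t+O(1)$, which proves \eqref{law}.

\subsection{The error}

\begin{lemma}\label{lem:error}
The error $R=\partial_t\bar h-\mathcal M(\bar h)$ satisfies $\|R(t)\|_2\lesssim t^{-1/4}$.
\end{lemma}

\begin{proof}
Let $e_j=V_{\bar h}-\dot x_j-u_{k_j}((\cdot-x_j)/t)$. The profile equation gives
\[
R=\sum_j\big[e_jw_j+(K_{k_j^t}-K_{\bar h})w_j\big]+\partial_t\varphi_t*h_c+(V_{\bar h}-K_{\bar h})(\varphi_t*h_c').
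\]
The last two terms are $O(\log\frac1t)$ in $L^2$.

Let $\mathcal T_h$ denote either $K_h$ or $v\mapsto\Im[z'\cC_h(v/z'^2)]$. We claim that
\begin{equation}\label{local}
\|(\mathcal T_{\bar h}-\mathcal T_{k_j^t})w_j\|_2\lesssim t^{-1/4}.
\end{equation}
Let $I=\{|x-x_j|\leq\sqrt t\}$. The part of $w_j$ outside $I$ is $O(1)$ in $L^2$, so we may replace $w_j$ by $\mathbf 1_Iw_j$. Outside $2I$, the size of the kernel gives the pointwise bound $C/|x-x_j|$, which suffices. On $2I\times2I$, the kernel of $\mathcal T_h$ depends only on $h|_{2I}$. There (A) and \eqref{close} give the bound $Ct^{1/4}\|w_j\|_2\lesssim t^{-1/4}$. This proves \eqref{local}.

With the second choice of $\mathcal T$, \eqref{ident} gives $e_j'=(\mathcal T_{\bar h}-\mathcal T_{k_j^t})w_j+\mathcal T_{\bar h}(\bar h'-w_j)$. The last term is $O(1)$ in $L^2(|x-x_j|\leq d)$, since the other $w_i$ are bounded in $L^1$, and are $O(t)$ on $|x-x_j|\leq2d$. On the whole line $\|e_j'\|_2\lesssim t^{-1/2}$. Finally, $e_j(x_j)=0$ by \eqref{ode}. Thus $|e_j|\lesssim t^{-1/4}|x-x_j|^{1/2}$ for $|x-x_j|\leq d$, and $|e_j|\lesssim t^{-1/2}|x-x_j|^{1/2}$ elsewhere. Hence $\|e_jw_j\|_2\lesssim t^{-1/4}$.
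\end{proof}

We rescale the time interval $[t,2t]$ to $s\in[1,2]$ by setting
\[
h^t(s,y)=\bar h(ts,ty),\qquad R^t(s,y)=tR(ts,ty),\qquad y_j^t(s)=x_j(ts)/t .
\]
For every $m$,
\begin{equation}\label{bumps}
\partial_yh^t=\sum_j\frac1s\,k_j'\Big(\frac{y-y_j^t(s)}s\Big)+O_{H^m}(t^{1/2}).
\end{equation}
So $h^t$ is bounded in every $\cE^m$, and $\|R^t\|_{H^m}\lesssim_m\log\frac1t$ by Lemma~\ref{lem:maps}. Lemma~\ref{lem:error} gives $\|R^t\|_2\lesssim t^{1/4}$. By interpolation,
\begin{equation}\label{Rt}
\sup_{1\leq s\leq2}\|R^t(s)\|_{H^1}\lesssim_{\mu'}t^{\mu'}\qquad\text{for every }\mu'<\tfrac14 .
\end{equation}

\section{The linearized problem}\label{sec:linear}

\subsection{Energy estimates}

Let $h$ range over a set which is bounded in every $\cE^m$. Write $D=D_h(x,x+\alpha)$ and $\bar g=D_g(x,x+\alpha)$. We have
\[
\partial_1F(p,p)=-\partial_2F(p,p)=2Q(p),\qquad\frac2\pi\,\pv\int\frac{\bar g-g(x)}{\alpha^2}\,d\alpha=-\Lambda g .
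\]
The linearization of \eqref{muskat} is therefore $\partial_sg=Lg$, where
\begin{equation}\label{L}
L=-v\,\partial_x-Q(h)\Lambda+\mathcal B_h,\qquad\mathcal B_hg=\frac1\pi\,\pv\int\big[p_1\bar g+p_2\,g(x)\big]\frac{d\alpha}\alpha,
\end{equation}
with $v=V_h$ and
\[
p_1=\frac{\partial_1F(D,h)-2Q(h)}\alpha-h'(x)Q'(D),\qquad p_2=\frac{\partial_2F(D,h)+2Q(h)}\alpha .
\]
More generally, we allow $v$ in \eqref{L} to be $u_h$ plus any constant. Put
\[
\omega(x)=\int\frac{|h'(y)|+|h''(y)|+|h'''(y)|}{\langle x-y\rangle}\,dy .
\]

\begin{lemma}\label{lem:garding}
The operator $\mathcal B_h$ is bounded on every $H^m$, and there is $c_0>0$ such that
\begin{equation}\label{garding}
\langle Lg,g\rangle\leq-c_0\|g\|_{\dot H^{1/2}}^2+C\|g\|_2\big(\|\omega g\|_2+\|h'g\|_1\big).
\end{equation}
\end{lemma}

\begin{proof}
For $|\alpha|\leq1$ we have $|p_i|+|\partial_\alpha p_i|\lesssim\omega(x)$, and $\pv\int_{|\alpha|<1}\bar g\,d\alpha/\alpha$ is an average of truncated Hilbert transforms of $g$. For $|\alpha|>1$ we use $\int_{|\alpha|>1}|D-h|\alpha^{-2}d\alpha\lesssim\omega$ and $|\bar g|\leq|\alpha|^{-1/2}\|g\|_2$. This gives
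\[
|\mathcal B_hg|\lesssim\omega\,g^*+|h'|\,\|g\|_2,
\]
where $g^*$ is the sum of the maximal function and the maximal Hilbert transform of $g$. The $x$-derivatives of $p_i$ obey bounds of the same kind, so $\mathcal B_h$ is bounded on $H^m$. The same splitting gives $|v'|+|\Lambda Q(h)|\lesssim\omega$. Now \eqref{garding} follows from $\langle-vg',g\rangle=\frac12\int v'g^2$ and
\[
\langle Q(h)\Lambda g,g\rangle=\frac1{2\pi}\iint Q(h(x))\frac{(g(x)-g(y))^2}{(x-y)^2}\,dx\,dy+\frac12\int g^2\,\Lambda Q(h).\qedhere
\]
\end{proof}

Now let $h$ and $v$ depend continuously on $s\in[1,2]$. For $p\geq0$, the operators $[\langle\partial_x\rangle^p,v]\partial_x$ and $[\langle\partial_x\rangle^p,Q(h)]\Lambda$ map $H^p$ to $L^2$, with bounds that involve only derivatives of $v$ and $Q(h)$. By \eqref{garding} and the usual energy method, the equation $\partial_sg=Lg+f$ is well posed, and
\begin{equation}\label{energy}
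\|g\|_{C_sH^p}+\|g\|_{L^2_sH^{p+1/2}}\lesssim_p\|g(1)\|_{H^p}+\|f\|_{L^2_sH^{p-1/2}}.
\end{equation}
The constant does not depend on the size of $v$. Iterating \eqref{energy} on subintervals, we see that the propagator from $s=1$ to $s=2$ is bounded from $L^2$ to every $H^p$.

\subsection{Solving from time zero}

Let $\cU^t(s)$ be the propagator from time $s$ to time $2$ for $h=h^t$ and $v=V_h$. Let $\cV_j(s)$ be the one for $h=k_j(\cdot/s)$ and $v=u_h$. With $t_n=2^{-n}$ and $\mathcal Dg=g(2\,\cdot)$, define
\[
\cU_n=\mathcal D\,\cU^{t_{n+1}}(1),\qquad\cV_j=\mathcal D\,\cV_j(1),\qquad\Pi_{j,n}g=g\big(\cdot+x_j(t_n)/t_n\big).
\]
Thus $\cU_n$ carries a perturbation from time $t_{n+1}$ to time $t_n$, each viewed at its own scale. The operators $\cU_n:L^2\to H^{3/2}$ are uniformly bounded.

\begin{lemma}\label{lem:limit}
The following hold on $L^2$.

(i) $\Pi_{j,n}\cU_n\Pi_{j,n+1}^{-1}\to\cV_j$ strongly as $n\to\infty$.

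(ii) If $n_i\to\infty$, $\|\phi_i\|_2\leq1$ and $\Pi_{j,n_i}\phi_i\rightharpoonup0$ for every $j$, then $\limsup\|\cU_{n_i}^*\phi_i\|_2\leq2^{-1/2}$.

(iii) The spectrum of $\cV_j$ in $\{|\lambda|>2^{-1/2}\}$ is at most countable.
\end{lemma}

\begin{proof}
(i) We pass to the frame centered at $y_j^t(s)$. By \eqref{ode}, the generator $L^t$ in this frame is \eqref{L}, with $h$ the recentered slope and $v=u_h$. As $t\to0$, this slope converges to $k_j(\cdot/s)$ locally uniformly with all derivatives. Let $L^0$ be the limiting operator. For $g\in C_c^\infty$ we have $L^tg\to L^0g$ pointwise and $|L^tg|\lesssim\langle y\rangle^{-1}$, so the convergence holds in $L^2$.

Let $g$ solve $\partial_sg=L^0g$ with data in $C_c^\infty$, and let $\chi_R$ be a smooth cutoff at scale $R$. Since $|v|\lesssim|y|^{1/2}$, we have $(\partial_s-L^0)(\chi_Rg)\to0$ in $L^2_sL^2$ as $R\to\infty$. We compare $\chi_Rg$ with the solution for $L^t$ by means of \eqref{energy}, and let first $t\to0$ and then $R\to\infty$. By density, the recentered $\cU^t(s)$ converges strongly to $\cV_j(s)$ for every $s$. The case $s=1$ is (i).

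(ii) Let $t=t_{n_i+1}$. The function $\phi_i(s)=\cU^t(s)^*\mathcal D^*\phi_i$ solves the backward adjoint equation, and $\|\phi_i(2)\|_2^2\leq\frac12$. By \eqref{garding},
\[
\|\phi_i(1)\|_2^2+2c_0\int_1^2\|\phi_i(s)\|_{\dot H^{1/2}}^2\,ds\leq\frac12+C\int_1^2\big(\|\omega\phi_i(s)\|_2+\|\partial_yh^t\,\phi_i(s)\|_1\big)ds .
\]
By the proof of (i), $\phi_i(s,\cdot+y_j^t(s))\rightharpoonup0$ for each $s$ and $j$. These functions are bounded in $L^\infty_sL^2\cap L^2_sH^{1/2}$, so they tend to zero in $L^2([1,2]\times[-R,R])$ for every $R$. By \eqref{bumps}, on the set where all $|y-y_j^t(s)|>R$, both $\sup\omega$ and the $L^2$ norm of $\partial_yh^t$ are small when $R$ is large and $t$ is small. So the last integral tends to zero.

(iii) The same argument gives $\limsup\|\cV_j^*\phi_i\|_2\leq2^{-1/2}$ whenever $\phi_i\rightharpoonup0$ and $\|\phi_i\|_2\leq1$. Hence the essential norm of $\cV_j$ is at most $2^{-1/2}$, and the spectrum outside the disc of that radius consists of isolated eigenvalues.
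\end{proof}

By (iii), we may fix $\mu\in(\frac15,\frac14)$ such that no $\cV_j$ has spectrum on the circle $|\lambda|=2^\mu$. For a sequence $G=(G_n)_{n\geq N}$, let
\[
\|G\|_Z=\sum_{n\geq N}2^{\mu n}\|G_n\|_{H^{3/2}}.
\]

\begin{lemma}\label{lem:solve}
There is $C$ such that, for all large $N$ and all $f\in Z$, the system
\[
G_n=\cU_nG_{n+1}+f_n,\qquad n\geq N,
\]
has a solution with $\|G\|_Z\leq C\|f\|_Z$.
\end{lemma}

\begin{proof}
It suffices to prove this with $L^2$ in place of $H^{3/2}$, since the system itself then bounds $G_n$ in $H^{3/2}$. After multiplication by $2^{\mu n}$, the system is given by an operator on $\ell^1(L^2)$. This is the adjoint of the operator
\[
(\mathcal A\phi)_n=\phi_n-2^{-\mu}\,\cU_{n-1}^*\phi_{n-1}\qquad(\phi_n:=0\text{ for }n<N)
\]
on $c_0(L^2)$. By the Hahn--Banach theorem, it is enough to show that $\sup_n\|\phi_n\|_2\leq C\sup_n\|(\mathcal A\phi)_n\|_2$, uniformly for large $N$.

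If this fails, there are $N_i\to\infty$, sequences $\phi^i$ and indices $n_i\geq N_i$ with $\sup_n\|\phi_n^i\|_2=\|\phi_{n_i}^i\|_2=1$ and $\mathcal A\phi^i\to0$. Along a subsequence, $\Pi_{j,n_i+l}\phi^i_{n_i+l}\rightharpoonup\psi_{j,l}$ for all $j$ and all $l\in\mathbb Z$. By Lemma~\ref{lem:limit}(i),
\[
\psi_{j,l}=2^{-\mu}\cV_j^*\psi_{j,l-1},\qquad\|\psi_{j,l}\|_2\leq1 .
\]
An operator with no spectrum on the unit circle has no nonzero bounded two-sided orbit. Hence $\psi_{j,l}=0$. Lemma~\ref{lem:limit}(ii), applied to $\phi^i_{n_i-1}$, now gives $1\leq2^{-\mu-1/2}$, which is false.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{One dyadic step}

The function $h^t+g$ solves \eqref{muskat} on $[1,2]$ if and only if
\begin{equation}\label{pert}
\partial_sg=Lg+\mathcal N(g)-R^t,
\end{equation}
where $L$ is the linearization at $h=h^t$. With $\mathcal K(h)=K_h-V_h$, the nonlinearity is
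\[
\mathcal N(g)=\big[\mathcal K(h+g)-\mathcal K(h)\big]g'+\big[\mathcal K(h+g)-\mathcal K(h)-D\mathcal K(h)g\big]h' .
\]
Let $Y=C([1,2];H^{3/2})\cap L^2([1,2];H^2)$. By Lemma~\ref{lem:maps}, $\mathcal N$ is smooth from the unit ball of $Y$ to $L^2_sH^1$, uniformly in $t$, and
\[
\|\mathcal N(g_1)-\mathcal N(g_2)\|_{L^2_sH^1}\lesssim(\|g_1\|_Y+\|g_2\|_Y)\|g_1-g_2\|_Y .
\]
Fix $\mu'\in(\mu,\frac14)$. By \eqref{energy} with $p=\frac32$, \eqref{Rt} and the contraction principle, \eqref{pert} has a unique small solution in $Y$ whenever $t$ and $\|g(1)\|_{H^{3/2}}$ are small. It is a Lipschitz function of $g(1)$, and
\begin{equation}\label{Ybound}
\|g\|_Y\lesssim\|g(1)\|_{H^{3/2}}+t^{\mu'} .
\end{equation}
For $t=t_{n+1}$, write $\mathcal Dg(2)=\cU_ng(1)+\mathcal R_n(g(1))$. Then $\|\mathcal R_n(0)\|_{H^{3/2}}\lesssim t_n^{\mu'}$. On the ball of small radius $\rho$ in $H^{3/2}$, the Lipschitz constant of $\mathcal R_n$ is $O(\rho+t_n^{\mu'})$.

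\subsection{Construction of the solution}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We solve
\begin{equation}\label{chain}
G_n=\cU_nG_{n+1}+\mathcal R_n(G_{n+1}),\qquad n\geq N .
\end{equation}
Write $\mathcal R(G)=(\mathcal R_n(G_{n+1}))_{n\geq N}$. Since $\mu'>\mu$, we have $\|\mathcal R(0)\|_Z\to0$ as $N\to\infty$. Let $G^{(0)}=0$, and let $G^{(1)}$ be given by Lemma~\ref{lem:solve} with $f=\mathcal R(0)$. For $l\geq1$, let $G^{(l+1)}-G^{(l)}$ be given by the same lemma with $f=\mathcal R(G^{(l)})-\mathcal R(G^{(l-1)})$. For small $\rho$ and large $N$, the iterates stay in the ball of radius $\rho$ in $Z$, and
\[
\|G^{(l+1)}-G^{(l)}\|_Z\leq\tfrac12\|G^{(l)}-G^{(l-1)}\|_Z .
\]
The limit solves \eqref{chain} and satisfies $\|G_n\|_{H^{3/2}}\leq\rho\,t_n^\mu$.

By \eqref{chain}, the solutions of \eqref{pert} with $t=t_{n+1}$ and $g(1)=G_{n+1}$ fit together into a solution $h$ of \eqref{muskat} on $(0,t_N]$. By \eqref{Ybound},
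\[
\|(h-\bar h)(t,t\,\cdot)\|_{H^{3/2}}\lesssim t^\mu .
\]
Also $\|(\varphi_t*h_c-h_c)(t\,\cdot)\|_{H^1}\lesssim t^{1/2}$. Together these give \eqref{gbound}. The law \eqref{law} was proved in Section~\ref{sec:approx}, and the convergence to $h_0$ follows from \eqref{tail}, \eqref{law} and \eqref{gbound}.

For the higher derivatives we use Angenent's parameter trick \cite{Ang}. For any small $t$, rescale $h$ on $[t,2t]$ to $h^t+g$, so that $g$ is small in $Y$. The function
\[
g_\lambda(s,y)=(h^t+g)\big(s,y+\lambda(s-1)\big)-h^t(s,y)
\]
has the same initial value as $g$. It solves \eqref{pert} with the additional term $\lambda\,\partial_y(h^t+g_\lambda)$. By uniqueness and the implicit function theorem, $\lambda\mapsto g_\lambda\in Y$ is smooth near $0$, with bounds independent of $t$. Differentiating $m\geq1$ times at $\lambda=0$ and setting $s=2$ bounds $\partial_y^m(h^t+g)(2)$ in $H^{3/2}$. Hence $\|\partial_x^mh(2t)\|_\infty\lesssim_mt^{-m}$. Smoothness in time then follows from the equation.
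\end{proof}

\end{document}
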